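\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\age}{age}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Mb}{\overline M_{0,n}}

\begin{document}

\title{Hurwitz spaces of Galois covers with a large ramification class are of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that there is an absolute constant $N_0$ with the following property. If a finite group $G$ is generated by a conjugacy class $c$ with at least $N_0$ elements, of any order, then every component of the Hurwitz space of $G$-covers of $\PP^1$ with sufficiently many unordered branch points, all of type $c$, is of general type. Hence only finitely many pairs $(G,c)$ with trivial center have unirational Hurwitz spaces of arbitrarily large dimension.
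\end{abstract}

\maketitle

{\footnotesize
{\bf MSC(2020):} Primary 14H10, 14H30; Secondary 14E08, 12F12, 20C15.

{\bf Keywords.} Hurwitz space, Galois cover, Kodaira dimension, Bogomolov inequality.}

\section{Introduction}

This paper concerns the question of which Galois covers of the projective line can be written down with free parameters.

Let $G$ be a finite group generated by a nontrivial conjugacy class $c$. Denote by $H_n(G,c)$ the coarse moduli space of connected $G$-covers of the complex $\PP^1$ with $n$ unordered branch points and all branch cycles in $c$, taken up to M\"obius transformations. Each of its components is a finite cover of $M_{0,n}/S_n$. These spaces govern the regular inverse Galois problem \cite{FV,De} and the Cohen--Lenstra heuristics over function fields \cite{EVW}, and one would like to know when they are unirational.

It is classical that they are unirational for all $n$ when $G$ is cyclic, and when $c$ is the class of transpositions in $S_3$, $S_4$ or $S_5$. Most later work also concerns transpositions in $S_d$. Gei\ss\ \cite{Ge} proved unirationality for $d=6$ and finitely many $n$. Schreyer and Tanturri \cite{ST} added another case and asked whether there are only finitely many with $d\ge6$ and genus at least $10$. In the opposite direction, Farkas \cite{Fa} found isolated examples with effective canonical class. Farkas and Mullane \cite{FM} obtained a uniform result for \emph{ordered} branch points, and observed that the examples with $d\le5$ rule out its analogue for unordered ones.

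It is natural to ask, among all finite groups, how many such examples there are. We call $(G,c)$ \emph{exceptional} if, for infinitely many $n$, some component of $H_n(G,c)$ is not of general type.

\begin{theorem}\label{main}
There is an absolute constant $N_0$ such that no pair $(G,c)$ with $|c|\ge N_0$ is exceptional.
\end{theorem}

Neither the structure of $G$ nor the order of the elements of $c$ is restricted. A group with trivial center acts faithfully on $c$, so we obtain the following.

\begin{corollary}
Only finitely many pairs $(G,c)$ with $Z(G)=1$ are exceptional. In particular, all but finitely many nonabelian finite simple groups have no exceptional class.
\end{corollary}

As in \cite{HM}, we write the canonical class as the sum of a big class and pseudo-effective ones. The latter come from the relative Bogomolov inequality \cite{Mo}; Bogomolov classes of syzygy bundles on Hurwitz spaces were studied in \cite{DP}. We apply the inequality to the regular representation of $G$, equipped with \emph{random} local exponents. After averaging, the estimates along the boundary reduce to the Fourier series of the sawtooth function and hardly depend on $G$. They fall slightly short when two commuting branch cycles collide. We repair this with heights of ramification divisors, in the spirit of Nori's use of the Hodge index theorem \cite{No}.

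We note that the proof does not compute $N_0$, so it decides no particular small pair. The classification of finite simple groups enters through Theorem \ref{simple} and Lemma \ref{kernel}.

In section 2, we describe the canonical class and isolate the boundary divisors that need attention. Section 3 constructs the pseudo-effective classes and derives a numerical criterion. Sections 4 and 5 verify the criterion, apart from commuting pairs, according to the effective order of $c$. Section 6 treats commuting pairs and completes the proof.

\section{Preliminaries}

Throughout, $N=|c|$, the elements of $c$ have order $e$, and $c^j$ is the class of $g^j$ for $g\in c$.

\subsection{The canonical class}

For $k\le n/2$, let $\Delta_k\subset\Mb$ be the boundary divisor along which $k$ points split off. Put $\Delta=\sum\Delta_k$ and $\psi=\sum\psi_i$. The classes $\psi_i$ are nef and big, and
\[
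\psi=\sum_k[k]\,\Delta_k,\qquad [k]:=\frac{k(n-k)}{n-1},\qquad K_{\Mb}+\Delta=\psi-\Delta .
\]
Let $Y$ be a smooth projective model of a component of $H_n(G,c)$ with a morphism to $\Mb/S_n$. We regard $\psi$ and $\Delta_k$ as $\QQ$-divisors on $Y$.

Let $E\subset Y$ be a prime divisor, and take a general small disc transversal to $E$, with coordinate $t$. Over the disc the branch points are Puiseux series in $t$. Their stable limit is a tree of spheres, on which the loop around $t=0$ acts by an automorphism $\sigma$ permuting the marked points. For a node $\xi$, let $k_\xi$ be the number of marked points on its smaller side, and let $s_\xi>0$ be the $t$-order of its smoothing parameter. The coefficient of $E$ in $\Delta_k$ is $\sum_{k_\xi=k}s_\xi$.

Choose coordinates $w_l$ along the boundary stratum through the limit with $\sigma^*w_l=e^{2\pi i\epsilon_l}w_l$ and $0\le\epsilon_l<1$, and put $\age(\sigma)=\sum\epsilon_l$. A local generator of $K+\Delta$ is the product of the $dw_l$ and the logarithmic differentials of the smoothing parameters. Let $A_E-1$ be the order of its pull-back along $E$. Since $w_l$ vanishes to order at least $\epsilon_l$,
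\begin{equation}\label{canonical}
K_Y\equiv\psi-\Delta+\sum_E(A_E-1)E,\qquad A_E\ge\age(\sigma).
\end{equation}
Moreover, $A_E\ge1$ if there is no node and $\sigma=1$.

\subsection{Small divisors and their germs}

Fix a constant $C$. We call $E$ \emph{small} if $A_E\le1$ and $\sum s_\xi k_\xi\le C$.

\begin{lemma}\label{small}
If $E$ is small and $n$ is large, then one sphere carries all but boundedly many marked points, and $\sigma$ is the identity on it. The $s_\xi$ have bounded denominators. The bounds depend only on $C$.
\end{lemma}

\begin{proof}
Suppose that the first power of $\sigma$ preserving a sphere with $r$ special points rotates it with order $q\ge2$. The tangent space of $M_{0,r}$ is the sum of the tangent lines at these points, modulo $\mathfrak{sl}_2$. A free orbit has age $(q-1)/2\ge q/4$, at most two points are fixed, and $\mathfrak{sl}_2$ has age $1$. Hence $1\ge\age(\sigma)\ge(r-2)/4-1$, so $q\le r\le10$.

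If the orbit of $\xi$ has length $o$, then $\sigma^{2\cdot10!\,o}$ is trivial on both adjacent spheres, so $2\cdot10!\,os_\xi\in\ZZ$. As $os_\xi k_\xi\le C$, all $k_\xi$ are bounded. The sphere lying on the larger side of every node therefore has more than $10$ special points, and $\sigma$ is trivial on it. Its nodes have $o=1$, so there are boundedly many of them.
\end{proof}

We call this the \emph{main} sphere. Let $G_0$ be the monodromy group of the limit cover over it. Contracting the other spheres, we obtain a branch curve $B\subset\PP^1\times\text{disc}$. Each node of the main sphere gives a \emph{germ} $b$ of $B$. The braid monodromy around $t=0$ changes the tuple of branch cycles by conjugation with an element that centralizes $G_0$. If $G_0=G$, the tuple is fixed. By the Zariski--van Kampen theorem, each germ then carries a $G$-cover branched only along $B$.

Let $\age(b)$ be the part of $\age(\sigma)$ that comes from the spheres contracted to $b$. Summing over the nodes contracted to $b$, put
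\[
w_0(b)=\age(b)+\sum s_\xi(k_\xi/2-1),\qquad Q(b)=\sum s_\xi k_\xi^2 .
\]

\begin{lemma}\label{germs}
Let $k,s$ belong to the node of $b$ on the main sphere. Then one of the following holds.
\begin{enumerate}
\item[\rm(1)] $k=2$, and $b$ is $x^2=t^M$ with $M=2s$. Here $w_0=0$ and $Q=2M$.
\item[\rm(2)] As a plane curve germ, $b$ has type $A_{M-1}$ with $M\ge1$. Moreover, $w_0\ge1/2$ and $Q\ge2M$.
\item[\rm(3)] $k=3$, $s=1$ and $w_0\ge1/2$. Either $b$ is an ordinary triple point, or there is a second node with $k_\xi=2$ and $s_\xi\ge1/2$.
\item[\rm(4)] $w_0\ge1$, with strict inequality if $k>6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $k\ge3$. The sphere adjacent to the main one is rotated with order $q$, the denominator of $s$. Let it have $r$ further special points. Its moduli space is open in $\PP(\CC^r/\CC)$. Every nontrivial character of $\ZZ/q$ occurs in $\CC^r/\CC$, and so does the trivial one if $r>q$. Hence $\age(b)\ge(q-1)(q-2)/(2q)$, and $\age(b)\ge(q-1)/2$ if $r>q$. This gives (4) for $q\ge4$. For $q=1$ we have (3) or (4).

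Let $q=3$. If $r>3$, or if $r=3$ and $k\ge6$, or if $s\ge4/3$, we have (4). There remain $k=3$ and $s=1/3,2/3$. These are a smooth germ and a cusp, and they satisfy (2).

Let $q=2$. If $s\ge3/2$, or $k\ge6$, or $r\ge3$ and $k\ge4$, we have (4). If $s=1/2$ and $k=3$, the germ is a node and satisfies (2). There remains $s=1/2$, $k=4$, $r=2$, with two further nodes of order $s'$. The leading form of the equation is $(x^2-t)^2$, so the germ has multiplicity $2$ and type $A_{M-1}$. The discriminant has order $6+4s'$, and this equals the Milnor number plus $3$. Thus $M=4+4s'$ and $Q=2M$.
\end{proof}

For $g,h\in c$, let $m=m(g,h)$ be the least positive integer for which $ghg\cdots=hgh\cdots$, with $m$ factors on each side. The pair $(g,h)$ defines a cover branched along $x^2=t^M$ exactly when $m\mid M$.

\subsection{Two known theorems}

\begin{theorem}[Moriwaki \cite{Mo}]\label{moriwaki}
Let $\pi:X\to S$ be a surjective projective morphism of smooth quasi-projective complex varieties, whose general fiber is a connected curve. Let $\cF$ be a vector bundle of rank $r$ that is semistable on a smooth fiber. Then $\pi_*\big(2rc_2(\cF)-(r-1)c_1(\cF)^2\big)$ is weakly positive.
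\end{theorem}

We use it when $S$ is the complement of a set of codimension two in a finite normal cover of $Y$. The push-forward of this class to $Y$ is then pseudo-effective.

\begin{theorem}\label{simple}
Let $T$ be a nonabelian finite simple group, and let $D(T)$ be the least degree of a nontrivial complex representation of $T$.
\begin{enumerate}
\item[\rm(1)] {\rm(Liebeck--Shalev \cite{LS})} There is an absolute constant $C_0$ such that, for any nontrivial class $S\subset T$, every element of $T$ is a product of at most $C_0\log|T|/\log|S|$ elements of $S$.
\item[\rm(2)] {\rm(Landazuri--Seitz \cite{LaS})} For $T$ of Lie type, $D(T)/\log|T|\to\infty$ as $|T|\to\infty$.
\end{enumerate}
\end{theorem}

\section{The Construction of Pseudo-effective Classes}

In view of \eqref{canonical}, we look for pseudo-effective classes $v\psi-\sum\lambda(E)E$ in which the $\lambda(E)$ are large compared with $v$.

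Pass to a finite normal cover $Y'$ of $Y$, from which sets of codimension two will be removed as needed. By \cite{ACV}, we may assume that there is a family of admissible $G$-covers $\mathcal X\to\mathcal P\to Y'$ in which the branch points $p_1,\dots,p_n$ and all ramification points $P$ are sections. Let $g_P\in c$ be the distinguished generator of the stabilizer of $P$. We write $\pi$ for the projections to $Y'$. Classes on finite covers are always pushed forward and divided by the degree. A section $P$ over $p_i$ has normal class $-\psi_i/e$, so $\widetilde B=e\sum P$ satisfies $\pi_*\widetilde B^2=-\psi$.

\subsection{Heights}

A \emph{kernel} is a real, $G$-invariant, positive semidefinite matrix $K$ on $c\times c$ with zero row sums. Its diagonal entry is denoted by $v$. For a node $\xi$, let $H$ be generated by the branch cycles $g_1,\dots,g_k$ on its smaller side. Let $\mu_\xi$ be the sum of the uniform probability measures on their $H$-conjugacy classes.

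\begin{proposition}\label{height}
A kernel gives a pseudo-effective class $v\psi-\sum\lambda(E)E$ with
\[
\lambda(E)\ge\sum_\xi s_\xi K(\mu_\xi,\mu_\xi).
\]
If $K$ is positive definite modulo constants, then $\lambda(E)\to\infty$ as $n\to\infty$, uniformly over small $E$ with $G_0\ne G$.
\end{proposition}

\begin{proof}
By linearity and continuity, we may assume that $K$ is the $G$-average of $\varphi\otimes\varphi$, where $\varphi:c\to\QQ$ has sum zero. Then $R=e\sum\varphi(g_P)P$ has degree zero on the fibers, and $\pi_*R^2=-v\psi$. Add a vertical $\QQ$-divisor to obtain $R_*$, orthogonal to all fiber components. Theorem \ref{moriwaki}, applied to $\cO\oplus\cO(jR_*)$ for divisible $j$, shows that $-\pi_*R_*^2$ is pseudo-effective.

Let $\lambda(E)$ be the coefficient of $E$ in $\pi_*(R_*^2-R^2)$. It is $1/|G|$ times the energy of the electric current on the dual graph of the fiber, where the sources are the degrees of $R$ and the resistances are the thicknesses of the nodes. Let the monodromy at $\xi$ have order $o$. The preimage of the smaller side of $\xi$ has $|G|/|H|$ connected components. Each has total source $|H|\varphi'(\mu_\xi)$ for a conjugate $\varphi'$ of $\varphi$. This leaves through $|H|/o$ edges of resistance $s_\xi/o$. The first assertion follows from the Cauchy--Schwarz inequality.

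For the second, apply the same argument to the components over the main sphere. The corresponding measure $\mu$ has mass $n-O(1)$ and is supported on $c\cap G_0\ne c$, so $K(\mu,\mu)\gg n^2$. By Lemma \ref{small}, the current leaves through boundedly many edges, whose resistances are bounded below.
\end{proof}

\subsection{Weighted representations}

A \emph{weighted representation} is a representation $W$ of $G$ with an increasing filtration $W_{g,\le a}$ for each $g\in c$. We require that the filtrations be compatible with conjugation, and that $g$ act on the graded piece of weight $a$ by $e^{2\pi ia}$. Subrepresentations and quotients inherit filtrations. We call $W$ \emph{semistable} if no nonzero subrepresentation has smaller mean weight.

As usual (cf.\ \cite{FW}), $W$ has a Harder--Narasimhan filtration. Its graded pieces $W_l$ are semistable, of dimensions $r_l$ and increasing mean weights $\bar a_l$. For a real number $\alpha$, put
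\[
\omega=\sum_{\text{weights }a}(a-\alpha)^2,\qquad \kappa=\sum_lr_l(\bar a_l-\alpha)^2,\qquad v=\omega-\kappa ,
\]
where weights are counted with multiplicity. The number $v$ does not depend on $\alpha$.

Let $\widetilde\cF$ be the bundle of $W$-valued functions on $\mathcal X$ that is trivial away from the sections $P$, and is generated near $P=\{w=0\}$ by the functions $w^{ea}u$ with $u\in W_{g_P,\le a}$. Let $\mathcal P_i$ be the $\PP^1$-bundle obtained by contracting all spheres not containing $p_i$, and let $B$ be its branch divisor. Away from the contracted spheres, the equivariant sections of $\widetilde\cF$ form a bundle on $\mathcal P_i$. Let $\cF_i$ be its reflexive extension, which we may assume to be locally free. Put
\[
\mathbf q(\cF_i)=-2\,\mathrm{ch}_2(\cF_i(\alpha B)),\qquad \mathbf q(\widetilde\cF)=-2\,\mathrm{ch}_2(\widetilde\cF(\alpha\widetilde B))=-\omega\widetilde B^2 .
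\]
The two bundles agree away from the contracted spheres. Hence
\begin{equation}\label{chern}
\pi_*\mathbf q(\cF_i)=\omega\psi-\sum_E\lambda_i^\alpha(E)E,
\end{equation}
where $\lambda_i^\alpha(E)$ is the localized Chern number $\mathbf q(\widetilde\cF)-\mathbf q(\cF_i)$ over a transversal disc. Let $\lambda_i(E)$ be the sum over $l$ of these numbers for $W_l$ and $\alpha=\bar a_l$. Let $\lambda(E)$ be its mean over $i$.

\begin{proposition}\label{bogomolov}
The class $(v+C_W/n)\psi-\sum\lambda(E)E$ is pseudo-effective, where $C_W$ depends only on $W$.
\end{proposition}

\begin{proof}
We may assume that $W$ is semistable, of dimension $r$ and mean weight $\alpha$. Then $r\,\mathbf q(\cF_i)=2rc_2-(r-1)c_1^2$.

We first show that consecutive distinct degrees in the splitting of $\cF_i$ on a general fiber differ by $1$. This is the isomonodromy argument of \cite{BHH,LL}. If there were a larger gap, the summands above it would form a subbundle $\cF'$ over an open subset of $Y'$. The flat logarithmic connection of $\cF_i$ gives a linear map
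\[
T_{\mathcal P_i}(-\log B)\longrightarrow\mathcal Hom(\cF',\cF_i/\cF').
\]
On a general fiber, the source is a sum of copies of $\cO(-1)$, because the Kodaira--Spencer map is bijective. The target has all degrees at most $-2$. So the map vanishes, and $\cF'$ comes from a subrepresentation. Its slope is $-n$ times the mean weight, which contradicts semistability.

Now extend the Harder--Narasimhan filtration of the general fiber to saturated subsheaves $\cF_{\le l}\subset\cF_i$, with quotients $\mathcal G_l$ of ranks $n_l$. Let $\zeta_l=c_1(\mathcal G_l)/n_l-c_1(\cF_i)/r$. Its fiber degree $\beta_l$ satisfies $|\beta_l|\le r$. Theorem \ref{moriwaki}, applied to the reflexive hulls of the $\mathcal G_l$, shows that
\[
\pi_*\Big(\mathbf q(\cF_i)+\sum n_l\zeta_l^2\Big)=\pi_*\mathbf q(\cF_i)+\sum n_l\beta_l^2\,\psi_i+2p_i^*\sum n_l\beta_l\zeta_l
\]
is pseudo-effective. Since $\beta_l-\beta_{l+1}=1$, we have
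\[
\sum n_l\beta_l\zeta_l=\sum_l\Big(c_1(\cF_{\le l})-\frac{\operatorname{rk}\cF_{\le l}}{r}\,c_1(\cF_i)\Big).
\]
The bundle $p_i^*\cF_i$ is filtered by line bundles of classes $a\psi_i$, where $a$ runs over the weights. The line bundle $p_i^*\det\cF_{\le l}$ maps nontrivially to an exterior power of it. Its class is therefore a bounded multiple of $\psi_i$ minus an effective divisor. So $\pi_*\mathbf q(\cF_i)+C_W\psi_i$ is pseudo-effective. Average over $i$ and use \eqref{chern}.
\end{proof}

\subsection{The local terms}

Let $\langle y\rangle$ be the representative of $y$ modulo $1$ in $[-1/2,1/2)$. For a unitary operator $h=e^{2\pi i\theta}$, put $S_\alpha(h)=\langle\theta-\alpha\rangle$.

Let $E$ be small with $G_0=G$, and let $p_i$ lie on the main sphere. Then $\lambda_i(E)$ is a sum of local terms $\lambda(b)$, one for each germ. So is the number $\lambda(E)$ in Proposition \ref{height}. A base change $t\mapsto t^j$ multiplies these terms by $j$.

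\begin{lemma}\label{local}
\leavevmode
\begin{enumerate}
\item[\rm(1)] For any $E$, each node $\xi$ contributes at least
\[
s_\xi\max\big(0,\ \tr S_{k\alpha}(h)^2-k^2\kappa\big)
\]
to $\lambda_i(E)$. Here $h$ is the product of the $k$ branch cycles on the side not containing $p_i$.
\item[\rm(2)] For kernels and for weighted representations, $\lambda(b)-vQ(b)$ depends only on the plane curve germ and its cover, and not on the projection $t$. It vanishes for a smooth germ.
\item[\rm(3)] Suppose that $b$ has a single node, and is homogeneous of degree $kp$ when $x,t$ have weights $p,q$. Let $y_l$ be the degrees of free homogeneous generators of $\cF_i$ at $b$. Then
\[
\lambda(b)\ge s\Big(\sum_l(y_l/p-k\alpha)^2-k^2\kappa\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a frame $f_l$ of $\cF_i$ near the image of a contracted tree. On a regular semistable model of $\mathcal X$ over the disc, saturate the resulting flag in $\widetilde\cF$. The graded pieces of $\widetilde\cF(\alpha\widetilde B)$ are $\cO(\alpha B+Z_l)\otimes I_l$, with $Z_l$ exceptional and $I_l$ of finite colength. Thus $\lambda_i^\alpha\ge-\sum Z_l^2$. The number $-Z_l^2$ is the Dirichlet energy of the coefficients of $Z_l$ on the dual graph. So $\xi$ contributes at least the integral, over an interval of length $s_\xi$, of the sum of the squared slopes of these coefficients. After a base change, all break points are vertices.

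The coefficient of $Z_l$ is the valuation of $f_l$ modulo $f_1,\dots,f_{l-1}$, minus $\alpha$ times the valuation of the equation of $B$. On the annulus at $\xi$, the equivariant functions have a basis $x^{u_l}e_l$, where $e_l$ is an eigenvector of $h$ with eigenvalue $e^{2\pi iu_l}$. It is orthogonal for the Gauss valuation of any irrational radius. The values of an orthogonal basis, modulo the value group, do not depend on the basis. So the slopes are congruent modulo $1$ to the numbers $u_l-k\alpha$.

Apply this to $W_l$ with $\alpha=\bar a_l$. The slopes then have sum zero. Moving the center from $k\bar a_l$ to $k\alpha$ raises their sum of squares by $k^2r_l(\bar a_l-\alpha)^2$. Summing over $l$ gives (1).

(2) On any smooth surface that is proper and generically finite over the local cover, take a divisor $\widetilde B$ that agrees with the pull-back of $B$ off the exceptional locus. Require that the ramification curves in each connected component of its support have the same generator $g$. Define $\widetilde\cF$ near this component as $\bigoplus\cO(-a\widetilde B)$, using the filtration for $g$. Compare this with the choice in which $\widetilde B$ has no exceptional part. Both bundles are sums of line bundles where they differ, so $\mathbf q(\widetilde\cF)+\omega\widetilde B^2$ is unchanged. Hence $\lambda^\alpha(b)-\omega(B^2-\widetilde B^2)$ is independent of all choices. For the stable model, $B^2-\widetilde B^2=Q(b)$. Now sum over the pieces $W_l$.

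For a kernel, the cover of the main sphere is connected. So $R_*$ is the numerical pull-back from the normal local cover, which does not involve $t$. Under $G$-equivariant changes of $\widetilde B$, the number $R^2$ changes as $v\widetilde B^2$ does. For a smooth germ, take $\widetilde B=B$.

(3) Off the singular point, the generators are a frame of $\widetilde\cF$. By homogeneity, $Z_l$ has coefficient $s(y_l/p-k\alpha)$ on the contracted sphere. The energy bound in (1) gives $\lambda^\alpha(b)\ge s\sum(y_l/p-k\alpha)^2$.

The Harder--Narasimhan filtration of $W$ filters $\widetilde\cF$ by the bundles of the $W_l$. It filters $\cF_i$ by subsheaves of finite colength in the bundles of the $W_l$. So $\lambda^\alpha(b)$ can only increase when $W$ is replaced by $\bigoplus W_l$. Replacing $\alpha$ by $\bar a_l$ on each piece then lowers it by $\kappa Q(b)$.
\end{proof}

We write $V(g,h)=\lambda(b)/s$ for the germ $x^2=t^M$ with branch cycles $g,h$. It does not depend on $M$, and $V(g,g)=4v$.

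\subsection{The criterion}

A \emph{system} is a nonnegative linear combination of kernels and weighted representations. We extend $v$, $\lambda$ and $V$ linearly.

\begin{theorem}\label{criterion}
Suppose that a system has the following properties.
\begin{enumerate}
\item[\rm(a)] $V(g,h)>4v/m$ whenever $m=m(g,h)\ge3$.
\item[\rm(b)] $\lambda(b)>v$ for the germs in Lemma {\rm\ref{germs}(3)}.
\item[\rm(c)] The combined bound of Lemma {\rm\ref{local}(1)} is positive whenever $2\le k\le6$.
\item[\rm(d)] $V(g,h)>2v$ for all distinct commuting $g,h\in c$.
\item[\rm(e)] Its kernel is positive definite modulo constants.
\end{enumerate}
Then $(G,c)$ is not exceptional.
\end{theorem}

\begin{proof}
Take $\varepsilon$ small, and then $n$ large. The class $\mathcal D=(1+\varepsilon)v\psi-\sum\lambda(E)E$ is pseudo-effective. By \eqref{canonical},
\[
K_Y\equiv\varepsilon\psi+\frac{1+10\varepsilon}{2v}\,\mathcal D+\sum_E(w_E-1)E,
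\]
where
\[
w_E\ge A_E+\sum_\xi s_\xi\big((\tfrac12-7\varepsilon)[k_\xi]-1\big)+\frac{1+10\varepsilon}{2v}\,\lambda(E).
\]
It suffices to show that $w_E\ge1$ for all $E$.

A node with $k_\xi\ge3$ contributes at least a fixed positive multiple of $s_\xi k_\xi$ to the middle sum. By (c), so does a node with $k_\xi=2$, once its share of $\lambda(E)$ is included. Thus $w_E\ge A_E+C^{-1}\sum s_\xi k_\xi$, with $C$ independent of $\varepsilon$ and $n$. We may therefore assume that $E$ is small. By (e) and Proposition \ref{height}, we may also assume that $G_0=G$. If there is no germ, then $w_E\ge A_E\ge1$. Otherwise,
\[
w_E\ge\sum_b\Big(w_0(b)+\frac{\lambda(b)}{2v}\Big)-O(\varepsilon)-O(1/n).
\]

We go through Lemma \ref{germs}. In case (1), the summand is $MV(g,h)/(4v)$. It equals $1$ for $M=1$, and exceeds $1$ otherwise, by (a), (d) and $m\mid M$. In case (2), Lemma \ref{local}(2) and case (1) give $\lambda(b)\ge2v$, so the summand is at least $3/2$. In cases (3) and (4), it exceeds $1$ by (b) and (c). By Lemma \ref{small}, these lower bounds take finitely many values, independently of $n$.

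Hence $w_E\ge1$, unless the only germ is $x^2=t$. In that case $s=1/2$ and $\lambda(E)\ge2v(1-2/n)$, so $w_E\ge1+3\varepsilon-O(1/n)>1$.
\end{proof}

\subsection{Hermitian weights}

Our weights will be the eigenvalues of Hermitian operators $A_g$ on a unitary representation, where $e^{2\pi iA_g}=g$ and $A_{xgx^{-1}}=xA_gx^{-1}$. Put $\Gamma(g,h)=\tr\big((A_g-\alpha)(A_h-\alpha)\big)$.

\begin{lemma}\label{covariance}
We have $\kappa\le N^{-1}\sum_{h\in c}\Gamma(g,h)$. If $g\ne h$ and $A_g,A_h$ commute, then $V(g,h)-2v\ge2(\Gamma(g,h)-\kappa)$.
\end{lemma}

\begin{proof}
Let $\bar A$ be the mean of the $A_h$, and let $\Pi$ be the orthogonal projection onto a subrepresentation $U$. An orthonormal basis adapted to the filtration of $U$ shows that the sum of the weights of $U$ is at least $\tr(A_g\Pi)=\tr(\bar A\Pi)$. Realize the $W_l$ as orthogonal summands, with projections $\Pi_l$. Summation by parts gives
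\[
\kappa\le\sum_l(\bar a_l-\alpha)\tr\big((\bar A-\alpha)\Pi_l\big).
\]
By the Cauchy--Schwarz inequality, $\kappa\le\tr(\bar A-\alpha)^2$, which is the first assertion. For the second, the generators at $x^2=t^2$ are $(x-t)^a(x+t)^{a'}u$, where $u$ runs over a joint eigenbasis of $A_g$ and $A_h$. Apply Lemma \ref{local}(3).
\end{proof}

Three homogeneous germs need a finer estimate: $x^2=t^3$, $x^2=t^4$ and the ordinary triple point. Their weights and degrees are
\[
(p,q,d)=(3,2,6),\quad(2,1,4),\quad(1,1,3).
\]
Let $z\in G$ be the monodromy of an orbit of the weighted circle action. It commutes with the local branch cycles. On each eigenspace of $z$, the module $\cF_i$ is graded and reflexive over $\CC[x,t]$, hence free, and $e^{2\pi iy_l}$ is the eigenvalue. Taking determinants shows that $\sum y_l$ over the eigenspace is $d$ times the trace of $A_g$ on it, averaged over the branches of the germ.

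Rotation through $2\pi/p$ on the $x$-axis is a closed loop. So the numbers $e^{2\pi iy_l/p}$ are the eigenvalues of an element $z_p\in G$ with $z_p^p=z$, and likewise for $q$. In particular, the distributions of $y_l$ modulo $p$ and modulo $q$ do not depend on the weights $A_g$.

Write $y_l-d\alpha=j_l+u_l$, where $u_l$ is a function $u$ of the eigenvalue of $z$. We take $j_l\in\ZZ$ for the first two germs, and $j_l\in\ZZ+\frac12$ for the third. Then
\begin{equation}\label{square}
\sum_l(y_l-d\alpha)^2=\sum_l(j_l^2-u_l^2)+2d\,\tr\big(u(z)(A_g-\alpha)\big),
\end{equation}
with the last term averaged over the branches. For the three germs we use, respectively,
\begin{equation}\label{integer}
j^2\ge4\cdot\mathbf 1_{3\nmid j}-3\cdot\mathbf 1_{2\nmid j},\qquad j^2\ge\mathbf 1_{2\nmid j},\qquad j^2\ge\tfrac14 .
\end{equation}

\subsection{The effective order}

From now on, we consider a sequence of pairs $(G,c)$ with $N\to\infty$, and $o(1)$ refers to this sequence. After passing to a subsequence, each $|c^j|$ either stays bounded or tends to infinity. The $j$ for which it stays bounded form a subgroup $\nu\ZZ$ with $\nu\ge2$. We put $\nu=\infty$ if this subgroup is zero, and call $\nu$ the \emph{effective order}.

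A sequence of systems is \emph{adequate} if (a), (b) and (c) eventually hold with a fixed positive margin. Kernels have nonnegative local terms. So adding a kernel with diagonal $o(1)$ preserves adequacy.

\section{Effective Order at Least $4$}

Put $\eta=1/\nu$ if $\nu$ is finite, and $\eta=1/6$ otherwise. Choose $\alpha\in[0,1)$ and numbers $\varphi(g)\in[-\eta/2,\eta/2]$, for $g\in c$, uniformly and independently. On the left regular representation, define
\[
A_g=\alpha+\varphi+S_{\alpha+\varphi}(g)\quad\text{on the span of the coset }\langle g\rangle x,\quad\text{where }\varphi=\varphi(x^{-1}gx).
\]
Only finitely many weighted representations occur. Let $\mathcal A$ be $12/|G|$ times their expectation. All quantities below carry the same normalization. For $d=3,4,6$, let $\delta_d$ be the largest value of
\[
\frac{12}{\pi^2}\sum_{j\in j_0\ZZ,\ j>0}\frac{(-1)^{j+1}b_{dj}}{j^2},\qquad b_j:=\frac{\sin\pi j\eta}{\pi j\eta},
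\]
over the integers $j_0\ge0$.

\begin{proposition}\label{random}
For any $\nu\ge2$, the system $\mathcal A$ has $v=1+\eta^2-o(1)$. Up to $o(1)$, it satisfies the following.
\begin{enumerate}
\item[\rm(1)] A node with $k\le6$ contributes at least $s_\xi$.
\item[\rm(2)] $V\ge(13-\delta_6)/9$ if $m=3$, and $V\ge(5-\delta_4)/4$ if $m=4$. An ordinary triple point has $\lambda\ge2-\delta_3$.
\end{enumerate}
Moreover, for distinct commuting $g,h$,
\begin{equation}\label{deficit}
V(g,h)-2v\ge-2\Big(\frac{1+\eta^2}{N}+\sum_{j\ge1,\ e\nmid j}\frac{\gamma_j}{|c^j|}\Big)=-o(1),\qquad\gamma_j:=\frac{6b_j^2}{\pi^2j^2}.
\end{equation}
\end{proposition}

\begin{proof}
The mean square of $\langle y\rangle$ is $1/12$, so $\omega=1+\eta^2$. Write $g=e^{2\pi i\theta}$. The Fourier series of $\langle y\rangle$ shows that the mean of $A_g-\alpha$ over $\varphi$ is
\begin{equation}\label{fourier}
\sum_{j\ge1}\frac{(-1)^{j+1}b_j}{\pi j}\sin2\pi j(\theta-\alpha).
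\end{equation}
If $g\ne h$, then $\varphi(x^{-1}gx)$ and $\varphi(x^{-1}hx)$ are independent. Integrating over $\alpha$ gives $\Gamma(g,h)=\sum_j\gamma_j\mathbf 1_{g^j=h^j}$. By Lemma \ref{covariance},
\[
\kappa\le\frac\omega N+\sum_{j\ge1}\frac{\gamma_j}{|c^j|},
\]
and \eqref{deficit} follows. This bound tends to $0$, because $\gamma_j=0$ whenever $|c^j|$ stays bounded. Since $k\alpha$ is uniform modulo $1$, Lemma \ref{local}(1) gives (1).

For (2), take $u\in[-1/2,1/2)$ in \eqref{square}. The number $d\alpha$ is uniform modulo $p$ and modulo $q$. So the right sides of \eqref{integer} have means $7/6$, $1/2$ and $1/4$, while $u^2$ has mean $1/12$. The first sum in \eqref{square} therefore contributes at least $13$, $5$ and $2$, respectively.

In the last term, $u(z)$ is $S_{d\alpha}(z)$ for $d=6,4$, and $S_{d\alpha+1/2}(z)$ for $d=3$. Its $j$-th Fourier mode pairs with the $dj$-th mode of \eqref{fourier}. In all three cases, the result is
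\[
\frac{12}{\pi^2}\sum_{j\ge1}\frac{(-1)^jb_{dj}}{j^2}\,\mathbf 1_{z^j=g^{dj}} .
\]
Since $z$ and $g$ commute, the $j$ with $z^j=g^{dj}$ form a subgroup $j_0\ZZ$. So the term is at least $-\delta_d$. Now divide by $p^2$ and use Lemma \ref{local}(3).
\end{proof}

\begin{lemma}\label{delta}
If $d\eta\le1$, then $\delta_d\le\max(1-d^2\eta^2,\,1/4)$. If $1\le d\eta\le2$, then $\delta_d\le1/4$. If $d\eta=3/2$, then $\delta_d\le1/9$. If $d\eta\in\ZZ$, then $\delta_d=0$.
\end{lemma}

\begin{proof}
The number $b_j$ is the mean of $\cos2\pi j\varphi$, and
\[
\frac{12}{\pi^2}\sum_{j\ge1}\frac{(-1)^{j+1}\cos2\pi jy}{j^2}=1-12\langle y\rangle^2 .
\]
Taking $y=dj_0\varphi$ for odd $j_0$, and $y=dj_0\varphi+1/2$ for even $j_0$, we see that the sum for $j_0\ge1$ is at most $1/j_0^2$. It vanishes if $dj_0\eta\in\ZZ$. For $j_0=1$, it is the mean of $1-12\langle d\varphi\rangle^2$. This equals $1-d^2\eta^2$ if $d\eta\le1$, and is nonpositive if $1\le d\eta\le2$.
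\end{proof}

\begin{theorem}\label{four}
If $\nu\ge4$, then $\mathcal A$ is adequate. If $\nu\ge6$, it remains adequate after adding a kernel with diagonal at most $\eta^2+o(1)$.
\end{theorem}

\begin{proof}
We have $v\le1+\beta\eta^2+o(1)$, with $\beta=1$ in the first assertion and $\beta=2$ in the second. Since $1+\beta\eta^2<5/4$, Proposition \ref{random}(1) gives (c), gives (a) for $m\ge5$, and gives (b) when there is a second node. By Proposition \ref{random}(2), it remains to check that
\[
\delta_6+12\beta\eta^2<1,\qquad\delta_4+4\beta\eta^2<1,\qquad\delta_3+\beta\eta^2<1 .
\]
These follow from Lemma \ref{delta}. For $\nu=4$ and $\nu=5$, the first reads $\frac19+\frac34<1$ and $\frac14+\frac{12}{25}<1$. In all other cases $d\eta\le1$.
\end{proof}

\section{Effective Order $2$ or $3$}

Here $\mathcal A$ falls short at $m=3$. We add representations in which $g^\nu$ is close to the identity.

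Let $S=c^\nu\cup c^{-\nu}\cup\{1\}$. It has bounded size and is stable under conjugation. Order its elements. The rule $ss'=s'(s'^{-1}ss')$ shows that the lexicographically least word of length $R$ representing a given element is nondecreasing. So the set $S^R$ of products of $R$ elements has size at most $(R+1)^{|S|}$. Hence we can choose $\Phi=S^R$ with
\[
|S^{R+1}|/|\Phi|\to1,\qquad|\Phi|^2=o(N).
\]
Note that $\Phi=\{1\}$ if $e=\nu$.

The function $\chi(x)=|x\Phi\cap\Phi|/|\Phi|$ is a nonnegative, positive definite class function. So $\chi=\sum_\rho\pi_\rho\tr\rho/\dim\rho$ for a probability measure $\pi_\rho$ on the irreducible representations. We have $\chi(g^\nu)\to1$. Thus every product of boundedly many conjugates of $g^{\pm\nu}$ tends to $1$ in the $L^2$-norm of the trace $\chi$.

On each $\rho$, put $A_g=\alpha+S_\alpha(g)$. Here $\alpha=1/4$ if $\nu=2$, and $\alpha$ is uniform on $\{0,1/3,2/3\}$ if $\nu=3$. Let $\mathcal B$ be the resulting system, with coefficient $12\pi_\rho/\dim\rho$ for $\rho$.

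The function $S_\alpha$ is continuous at the $\nu$-th roots of unity. So $S_\alpha(g)$ is $L^2$-close to $-g/4$ if $\nu=2$, and to $\frac2{3\sqrt3}\sin2\pi(\theta-\alpha)$ if $\nu=3$. Therefore $\omega$ tends to $3/4$ or $8/9$, respectively, and $\Gamma(g,h)=\omega\chi(gh^{-1})+o(1)$. There is no error term if $e=\nu$. Since $\chi$ is supported on $o(N)$ elements, Lemma \ref{covariance} gives $\kappa\to0$. For distinct commuting $g,h$, it gives
\begin{equation}\label{deficitB}
V(g,h)-2v\ge-o(1),\qquad\text{and}\qquad V(g,h)-2v\ge-2/N\quad\text{if }e=\nu .
\end{equation}

\begin{theorem}\label{twothree}
If $\nu=2$, then $\mathcal A+2\mathcal B$ is adequate. If $\nu=3$, then $3\mathcal A+\mathcal B$ is adequate.
\end{theorem}

\begin{proof}
Table \ref{table} lists the limit of $v$, and lower bounds up to $o(1)$ for the other quantities. Its last column covers both germs in Lemma \ref{germs}(3). The rows for $\mathcal A$ follow from Proposition \ref{random} and Lemma \ref{delta}.

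\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\nu$ & System & $v$ & $V$, $m=3$ & $V$, $m=4$ & $V$, $m\ge5$ & $\lambda(b)$\\ \hline
$2$ & $\mathcal A$ & $5/4$ & $13/9$ & $5/4$ & $1$ & $3/2$\\
$2$ & $\mathcal B$ & $3/4$ & $11/9$ & $1$ & $1$ & $3/4$\\ \hline
$3$ & $\mathcal A$ & $10/9$ & $13/9$ & $19/16$ & $1$ & $3/2$\\
$3$ & $\mathcal B$ & $8/9$ & $25/18$ & $8/9$ & $8/9$ & $0$\\ \hline
\end{tabular}
\vspace{0.15cm}
\caption{Local Terms in Effective Order $2$ and $3$}\label{table}
\end{table}

\textbf{Case (1)}: Assume that $\nu=2$. By Lemma \ref{local}(1), up to $o(1)$,
\[
V(g,h)\ge12\,\chi\big(S_{1/2}(gh)^2\big)=1+\frac{12}{\pi^2}\sum_{j\ge1}\frac{\chi((gh)^j)}{j^2}\ge1 .
\]
If $m=3$, then $(gh)^3=ghg^2hg$ is a product of three conjugates of $g^2$. So the terms with $3\mid j$ contribute $2/9$ in the limit. For $k=3$, spectral measures are symmetric under $y\mapsto-y$, since $\chi$ is real. The inequality $\langle y-\frac34\rangle^2+\langle-y-\frac34\rangle^2\ge\frac18$ gives the entry $3/4$.

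Thus $\mathcal A+2\mathcal B$ has $v\to11/4$, and the required inequalities are
\[
\tfrac{35}9>\tfrac{11}3,\qquad\tfrac{13}4>\tfrac{11}4,\qquad3>\tfrac{11}5,\qquad3>\tfrac{11}4 .
\]

\textbf{Case (2)}: Assume that $\nu=3$. The mean of $\langle y-2\alpha\rangle^2$ over the three values of $\alpha$ is at least $2/27$. This gives the entries $8/9$.

Let $m=3$. Use \eqref{square} with $u\in[-3/4,1/4)$. As $d\alpha$ runs through $0,2,4$, the number $u$ and the parity of $j$ do not change, while $j$ runs through all residues modulo $3$. The mean of $S_\alpha(g)$ over $\alpha$ tends to $0$ in $L^2$. So the last term of \eqref{square} is $o(1)$.

The group $\langle g,h\mid ghg=hgh,\ g^3=1\rangle$ is the binary tetrahedral group, whose center has order $2$. Hence $z_2^4=z^2\to1$ in $L^2$. So $y_l$ concentrates near $0,1,\frac12,-\frac12$ modulo $2$. At these points, $3\cdot\mathbf 1_{2\nmid j}+u^2$ takes the values $0,3,\frac{13}4,\frac14$. The last two points have equal mass, as $\chi$ is real. Their total mass $P$ is at most $1/2$, as $\chi(z)\ge0$. The point $1$ has mass at most $(1-P)/2$, as $\chi(z_2)\ge0$. So the mean value is at most $\frac32+\frac P4\le\frac{13}8$, and
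\[
V\ge\tfrac{12}9\big(\tfrac83-\tfrac{13}8\big)-o(1)=\tfrac{25}{18}-o(1).
\]

Thus $3\mathcal A+\mathcal B$ has $v\to38/9$, and the required inequalities are
\[
\tfrac{103}{18}>\tfrac{152}{27},\qquad\tfrac{57}{16}+\tfrac89>\tfrac{38}9,\qquad\tfrac{35}9>\tfrac{152}{45},\qquad\tfrac92>\tfrac{38}9 .
\]
In both cases, (c) is supplied by $\mathcal A$.
\end{proof}

\section{Commuting Branch Cycles}

It remains to arrange (d) and (e). By Proposition \ref{height}, a kernel $K$ raises $V(g,h)-2v$ by at least $2K(g,h)$ for distinct commuting $g,h$. So we need kernels with small diagonal that are positive enough on commuting pairs. Kernels are defined in the same way on any conjugacy class, and they pull back along equivariant maps. We write $I$ for the identity matrix and $J$ for the matrix of ones.

Let $\bar G$ be a nonabelian quotient of $G$ of least order. We keep the letter $g$ for an element of the image $\bar c$ of $c$. Then $M=[\bar G,\bar G]$ is the unique minimal normal subgroup of $\bar G$, and $\bar G=M\langle g\rangle$. The center of $\bar G$ is trivial, since otherwise the quotient by it would be cyclic. If $M$ is abelian, then $C_M(g)$ is central, hence trivial. Otherwise $M=T^k$ with $T$ nonabelian simple, and $M$ has trivial centralizer. In that case $g$ permutes the factors cyclically, so $|C_M(g)|\le|T|$.

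\begin{lemma}\label{kernel}
Suppose that $G=\bar G$ and $M=T^k$ with $|T|\to\infty$. Then every nontrivial class $c^j$ carries a kernel $K_j$ that is at least $1/|c^j|$ on all commuting pairs, equal pairs included. Its diagonal is $o(1)$, uniformly in $j$, unless $G=S_r$ and $c^j$ is the class of transpositions. In that case $K_j=I+o(1)$ entrywise.
\end{lemma}

\begin{proof}
We let $j$ vary arbitrarily along the sequence, and pass to subsequences freely. Put $u=g^j$ and $N'=|c^j|$. The group $M$ is transitive on $c^j$, because $g$ centralizes $u$. The group $G$ acts faithfully on $c^j$, because $M$ acts nontrivially. In particular $N'\to\infty$, and the first factor $T_1$ of $M$ has no fixed point on $c^j$.

Join two elements of $c^j$ if they do not commute. Let $\mathsf A$ be the adjacency matrix of this graph, and let $pN'$ be its degree. Every eigenvalue on functions of sum zero has multiplicity at least $D(T)$. Since $\tr\mathsf A^2=pN'^2$, such an eigenvalue is at most $\epsilon pN'$, where $\epsilon=(pD(T))^{-1/2}$. If $pD(T)\to\infty$, we may therefore take
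\[
K_j=\frac{\epsilon I-\mathsf A/(pN')}{1-\epsilon}+\frac J{N'} .
\]

To estimate $p$, let $\|x\|$ be the proportion of $c^j$ moved by $x$. This function is subadditive and invariant under conjugation, and $\|u\|=p$. Some element of $T_1$ has norm at least $1/2$, as $T_1$ has no fixed point. For $x,y\in T_1$, take $t=[u,x]$ if $u$ normalizes $T_1$, and $t=[[u,x],y]$ otherwise. Then $t\in T_1$ and $\|t\|\le4p$, and $t$ can be chosen nontrivial. By Theorem \ref{simple}(1),
\[
p\gg\frac{\log|t^{T}|}{\log|T|}.
\]
If $T$ is of Lie type, then $pD(T)\to\infty$ by Theorem \ref{simple}(2).

Let $T=A_r$. Then $D(T)=r-1$, so $pD(T)\gg\log|t^T|/\log r$. This tends to infinity if the size of the support of $t$ does. If $u$ does not normalize $T_1$, then $t$ can be any commutator in $T_1$, and we are done. Otherwise $u$ acts on $T_1$ as a permutation, with support of size $s$, say. The number of distinct $t=[u,x]$ is the size of the $A_r$-class of this permutation. If $s\to\infty$, it exceeds every fixed power of $r$, so some $t$ has large support and we are done again.

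There remains the case of bounded $s$. Since $u$ commutes with $g$, it acts on every factor with support of size $s$, so $N'\ge\binom rs^k$. Associate with a support the indicator function of the two-element subsets it contains, and project this function to the $S_r$-module of type $(r-2,2)$. Two supports meeting in $i$ points then have inner product
\begin{equation}\label{johnson}
\binom i2-\frac{i(s-1)^2}{r-2}+\frac{2}{(r-1)(r-2)}\binom s2^2 .
\end{equation}
Averaging over the $k$ factors gives a kernel with bounded diagonal. Commuting permutations have $i\ne1$, so on commuting pairs this kernel is at least $1/\binom r2$. Multiply it by $\binom r2/N'$. This factor is $o(1)$ unless $k=1$ and $s=2$. That is the case of transpositions, where the factor is $1$ and \eqref{johnson} is $I+O(1/r)$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
Suppose that there is a sequence of exceptional pairs with $N\to\infty$. Each component of $H_n(G,c)$ is a finite cover of a component of $H_n(\bar G,\bar c)$, so the pairs $(\bar G,\bar c)$ are exceptional too.

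It suffices to find, along a subsequence of either sequence, adequate systems satisfying (d). Indeed, adding a sufficiently small multiple of $I-J/N$ then gives (e), and Theorem \ref{criterion} yields a contradiction. We separate two cases.

\textbf{Case (1)}: Assume that $|C_M(g)|$ is bounded. We claim that $\bar c$ carries a kernel with bounded diagonal which is at least a positive constant on all commuting pairs, equal pairs included.

Suppose first that $\bar G$ is bounded. The noncommuting graph on $\bar c$ is connected, since each component is stable under conjugation by every element of $\bar c$. If $\mathsf L$ is its Laplacian, take $a\mathsf L-I+J/|\bar c|$ with $a$ large.

Suppose next that $|\bar G|\to\infty$. Then $|\bar c|\to\infty$. The commuting graph on $\bar c\subset gM$ has bounded degree $a<|C_M(g)|$. If $\mathsf C$ is its adjacency matrix, take $(a+1)I+\mathsf C-(2a+1)J/|\bar c|$. This proves the claim.

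Pull this kernel back to $c$, and take the adequate system for $(G,c)$ given by Theorem \ref{four} or \ref{twothree}. By \eqref{deficit} and \eqref{deficitB}, it has $V(g,h)-2v\ge-o(1)$ on commuting pairs. Adding a suitable $o(1)$ multiple of the kernel gives (d) and preserves adequacy.

\textbf{Case (2)}: Assume that $|C_M(g)|\to\infty$. Then $M=T^k$ with $|T|\to\infty$. Replace $(G,c)$ by $(\bar G,\bar c)$. The sizes of all nontrivial classes $c^j$ tend to infinity, so either $\nu=e$ or $\nu=\infty$. Take the adequate system given by Theorem \ref{four} or \ref{twothree}. Let $a\in\{1,3\}$ be the coefficient of $\mathcal A$ in it, and add the kernel
\[
K(g,h)=10K_1(g,h)+a\sum_{j\ge1,\ e\nmid j}\gamma_jK_j(g^j,h^j).
\]
By \eqref{deficit}, \eqref{deficitB} and Lemma \ref{kernel}, property (d) now holds. The diagonal of $K$ is $o(1)$, and we are done, unless $G=S_r$ and $g^{e/2}$ is a transposition. Then $e\equiv2\pmod4$.

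If $\nu=\infty$, then $e\to\infty$, and the diagonal is still $o(1)$. If $\nu=e\ge6$, the diagonal is
\[
\sum_{j\equiv e/2\ (e)}\gamma_j+o(1)=\frac{96}{\pi^4e^2}\sum_{i\ \mathrm{odd}}\frac1{i^4}+o(1)=\eta^2+o(1),
\]
which Theorem \ref{four} permits.

Finally, let $e=2$. Then $K=a'I+o(1)$ entrywise, for a constant $a'$. Two noncommuting transpositions have $m=3$, and $\mu_\xi$ gives mass $2/3$ to each of three transpositions. So $K(\mu_\xi,\mu_\xi)=\frac43a'+o(1)$. Three transpositions generate a group containing at most six transpositions, so for $k_\xi=3$ we have $K(\mu_\xi,\mu_\xi)\ge\frac32a'-o(1)$. Thus, up to $o(1)$, the kernel raises the left sides of (a) and (b) by at least as much as their right sides. The system remains adequate, which completes the proof.
\end{proof}

\end{document}
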